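\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\sX}{\mathsf{X}}
\newcommand{\sY}{\mathsf{Y}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\ord}{ord}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem*{main}{Main Theorem}
\numberwithin{equation}{section}

\begin{document}
\title{\bf Griffiths' Conjecture outside a Set of\\ Hausdorff Codimension Two}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\bf Abstract:} Let $D$ be a hypersurface with simple normal crossings in $\PP^n(\C)$. Griffiths' conjecture predicts the estimate $m_f(r,D)\le(n+1+\eps)T_f(r)$, whatever the degree of $D$. It is known for $n\le2$. For every $n$ and every $D$, we prove this estimate for all nonconstant holomorphic curves $f$ whose image is not contained in one fixed set of Hausdorff dimension $2n-2$. We also obtain a version for moving hypersurfaces, and a version on arbitrary projective manifolds with truncation level one and an extra error term.

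\section{Introduction}

The model for all second main theorems on holomorphic curves is the following result of H. Cartan \cite{Ca}. The sign ``$\|$'' indicates that a set of radii of finite Lebesgue measure is left out.

\begin{thmx}\label{A}
Let $f:\C\to\PP^n(\C)$ be linearly nondegenerate, and let $H_1,\dots,H_q$ be hyperplanes in general position. For each $\eps>0$,
$$\|\ \sum_j m_f(r,H_j)\le(n+1+\eps)T_f(r).$$
\end{thmx}

We fix some notation before discussing its extensions. Let $X$ be a smooth projective variety, $D$ an effective divisor, and $f:\C\to X$ a holomorphic curve not contained in $D$. We write $T_{f,L}(r)$ for the characteristic function of a line bundle $L$, and $T_f(r)$ for that of a fixed ample line bundle ($\mathcal O(1)$ on $\PP^n$). The proximity function is $m_f(r,D)$, and $N_f^{[1]}(r,D)$ is the counting function of the set $f^{-1}(D)$, without multiplicities. For a fixed Hermitian metric on $X$, put
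$$M_f(r)=\max_{|z|\le r}\|f'(z)\|.$$
A \textbf{moving hypersurface} $D$ of degree $d$ in $\PP^n$ is a holomorphic curve in the space $\PP^{n_d-1}$ of hypersurfaces of degree $d$, where $n_d=\binom{n+d}{n}$. It is \textbf{slowly moving} if its characteristic function $T_D(r)$ is $o(T_f(r))$. If $Q$ is its equation, then $m_f(r,D)$ is the mean of $\log(\|f\|^d\|Q\|/|Q(f)|)$ over $|z|=r$.

Part (i) below is due to Ru \cite{Ru} for fixed targets and to Dethloff and Tan \cite{DT} for moving ones. Part (ii) is due to Yan and Yu \cite{YY}, whose aim was to dispense with the nondegeneracy hypothesis.

\begin{thmx}\label{B}
Let $f:\C\to\PP^n(\C)$ be nonconstant, $n\ge2$. Let $D_1,\dots,D_q$ be slowly moving hypersurfaces of degrees $d_j$ which do not contain $f$. Then
$$\|\ \sum_j\frac1{d_j}m_f(r,D_j)\le(c+\eps)T_f(r)$$
for each $\eps>0$ in the following cases.

(i) The $D_j$ are in general position, $f$ is algebraically nondegenerate over their field of coefficients, and $c=n+1$.

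(ii) The $D_j$ are in $m$-subgeneral position, and $c=(m-\mu+1)(\mu+1)$ with $\mu=\min\{n,m/2\}$.
\end{thmx}

The constant $c$ has been studied extensively; for fixed targets see \cite{ES,HL,NC}. These results keep the factors $1/d_j$. Griffiths \cite{Gr} conjectured that they can be deleted when $D=\sum D_j$ has normal crossings. More generally, one expects
$$\|\ m_f(r,D)+T_{f,K_X}(r)\le\eps T_f(r)$$
for Zariski dense curves in any $X$. Vojta \cite{Vo} asks for this estimate, and for its truncation at level one, for all curves not contained in a proper algebraic subset. For general hypersurfaces of very high degree, an estimate with a weaker coefficient is proved in \cite{HVX}. Very recently Guo, Hou and Xie \cite{GHX2}, building on \cite{GHX1}, settled the case of surfaces.

\begin{thmx}\label{C}
Let $D$ be a simple normal crossings divisor on a smooth projective surface $X$, and let $\eps>0$. There is a proper algebraic subset such that every nonconstant $f:\C\to X$ not contained in it satisfies
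$$\|\ T_{f,K_X+D}(r)\le N^{[1]}_f(r,D)+\eps T_f(r).$$
\end{thmx}

In dimension three and higher the conjecture is open. We prove the conjectured estimate on $\PP^n$ for all $n$, with an exceptional set whose Hausdorff dimension is that of an algebraic hypersurface.

\begin{main}
Let $X$ be a smooth complex projective variety of dimension $n$, and let $D$ be a simple normal crossings divisor on $X$, possibly empty. There is a set $\E$ of Hausdorff dimension at most $2n-2$, with $D\subset\E\subset X$, which has the following properties. Let $f:\C\to X$ be a nonconstant holomorphic curve with $f(\C)\not\subset\E$, and let $\eps>0$.

(i) If the tangent bundle of $X$ is globally generated, then
$$\|\ m_f(r,D)+T_{f,K_X}(r)\le\eps T_f(r).$$

(ii) For arbitrary $X$, there is a constant $C=C(f,\eps)$ such that
$$\|\ T_{f,K_X+D}(r)\le N_f^{[1]}(r,D)+\eps T_f(r)+C\log^+\log^+M_f(r).$$
\end{main}

Take $X=\PP^n(\C)$, and let $D_1,\dots,D_q$ be any smooth hypersurfaces with normal crossings. As soon as one value of $f$ lies outside the null set $\E$, part (i) gives
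\begin{equation}\label{Pn}
\|\ \sum_j m_f(r,D_j)\le(n+1+\eps)T_f(r).
\end{equation}
This implies Griffiths' defect relation $\sum_jd_j\delta_f(D_j)\le n+1$. The constant is sharp, as is seen from curves omitting the coordinate hyperplanes. Theorem \ref{moving} extends (\ref{Pn}) to moving hypersurfaces. The last term in (ii) can be dropped whenever it is $o(T_f(r))$, for instance when $M_f(r)\le\exp(r^{O(1)})$.

\begin{remark}
We do not prove the full conjecture. The set $\E$ is not shown to be a countable union of algebraic subsets, and a Zariski dense curve inside $\E$ is not ruled out.
\end{remark}

The proof has two parts. In Section 3 we show that a curve violating the estimate is tangent to an algebraic foliation with conormal forms of positive degree along the curve. Lemma \ref{siegel} uses the averaging over jet orders introduced by Demailly \cite{De}. It is close to \cite[Proposition 2.3]{GHX2}, which draws on work of OpenAI on Witt jets. The way we count a crossing only once also appears in \cite{GHX2}. Lemma \ref{slopes} adapts the slope arguments of Miyaoka, Bost \cite{Bo}, Bogomolov--McQuillan \cite{BM} and Campana--P\u aun \cite{CP}.

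In Section 4 we show that such a curve cannot leave a thin set. We approximate the leaves by algebraic varieties, and move these varieties by holomorphic motions. Nothing needs to be known about the singularities of the foliation. This step is in the spirit of Yomdin's quantitative Sard theorem \cite{Yo} and of Zariski equisingularity \cite{PP}.

\section{Preliminaries on heights and slopes over differential fields}

Fix a countable algebraically closed field $k\subset\C$ over which $X$ and $D$ are defined. A curve is \textbf{$k$-dense} if it lies in no proper closed subvariety defined over $k$. In Sections 2 and 3, $f:\C\to X$ is $k$-dense and transcendental. We write $T=T_f$, so that $\log r=o(T(r))$.

Identify $k(X)$ with $f^*k(X)$. Let $K$ be the smallest field of meromorphic functions which contains it and is stable under $\partial=d/dz$. This field is countable. Fix radii $r=r_\nu\to\infty$ such that no element of $K^*$ has a zero or pole on $|z|=r$, and
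\begin{equation}\label{borel}
T(r+1/T(r))\le2T(r).
\end{equation}
By Borel's lemma, these conditions exclude only a set of finite measure. For $a\in K^*$ and $0\le\theta<1$ we have, along these radii,
\begin{equation}\label{lld}
T_a(r+\theta/T(r))=O(T(r)),\qquad m(r,a'/a)=o(T(r)).
\end{equation}
Indeed, the functions satisfying the first estimate for all $\theta$ form a field containing $k(X)$. The logarithmic derivative lemma with two radii shows that this field is stable under $\partial$, and gives the second estimate.

A \textbf{place} is a point $w$ with $|w|\le r$. Put $|a|_w=e^{-\ord_wa}$ if $|w|<r$, and $|a|_w=|a(w)|$ if $|w|=r$. For a function $\psi_w$ of the place, set
$$\int\psi=\lim_\nu\frac1{T(r)}\Big(\sum_{|w|<r}\psi_w\log\frac r{|w|}+\int_0^{2\pi}\psi_{re^{i\theta}}\frac{d\theta}{2\pi}\Big).$$
The limit is taken along a fixed nonprincipal ultrafilter, and $w=0$ has weight $\log r$. For $a\in K^*$ we have $\int\big|\log|a|\big|<\infty$, and Jensen's formula gives $\int\log|a|=0$.

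We write $\alpha\lesssim\beta$ if $\alpha_w\le\gamma_w\beta_w$, where $\gamma\ge1$, $\gamma=1$ at interior places, and $\int\log\gamma=0$. By (\ref{lld}), for a fixed $a\in K$ and on any set of places,
\begin{equation}\label{der}
|a|_w\lesssim1\quad\Longrightarrow\quad|a'|_w\lesssim1.
\end{equation}

A \textbf{model} is a smooth projective $k$-variety $Z$ with an inclusion $k(Z)\subset K$. It comes with a $k$-dense curve $g:\C\to Z$. A \textbf{bundle} is the generic fibre $V$ of a vector bundle $\mathcal V$ on a model, with scalars extended to $K$. It has a norm at each place. At an interior place the unit ball consists of the elements which are holomorphic sections of $g^*\mathcal V$ there. At a boundary place we use a Hermitian metric on $\mathcal V$.

Subspaces and quotients of a bundle are again bundles, as one sees by resolving a map to a Grassmannian on a larger model. Since models are compact, a bundle has finitely many bases such that at each place one of them is orthonormal (up to constant factors at boundary places). We call such a basis a \textbf{frame} at that place.

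Put $\deg V=-\int\log\|\sigma\|$ for $0\ne\sigma\in\det V$. This equals $\lim T_{g,\det\mathcal V}(r)/T(r)$. Let $\mu_{\max}(V)$ be the supremum of $\deg/\dim$ over nonzero subspaces, and $\mu_{\min}(V)$ its infimum over nonzero quotients. They are finite if $V\neq0$. The $\mu_{\min}$ of an extension is at least the minimum of those of its two pieces. If a nonzero linear map $u:V\to W$ has norm $\lesssim\kappa_w$, where $\kappa\ge1$ and $\int\log\kappa\le\eps$, then
\begin{equation}\label{slope}
\mu_{\min}(V)-\eps\le\mu_{\min}(u(V))\le\mu_{\max}(W).
\end{equation}

\begin{lemma}\label{HN}
(i) For each real $t$, a bundle $V$ has a largest subspace $V^{>t}$ with $\mu_{\min}>t$. Moreover $\mu_{\max}(V/V^{>t})\le t$.

(ii) We have $\mu_{\max}(V\otimes W)\le\mu_{\max}(V)+\mu_{\max}(W)$, and dually for $\mu_{\min}$.
\end{lemma}

\begin{proof}[{\bf Proof of Lemma \ref{HN}}]
(i) The function $\chi(U)=\deg U-t\dim U$ on subspaces is bounded above, and
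$$\chi(U+U')+\chi(U\cap U')\ge\chi(U)+\chi(U').$$
Take the least dimension in which its supremum is approached. Two nearly maximizing subspaces of that dimension coincide, because their intersection is also nearly maximizing. So the supremum is attained at a subspace $U$ with $\mu_{\min}(U)>t$ and $\mu_{\max}(V/U)\le t$. By (\ref{slope}), $U$ contains every subspace with $\mu_{\min}>t$.

(ii) On each model, the degree defines a real curve class which is nonnegative on effective divisors. For such a class, the maximal slope of subsheaves is additive under tensor products \cite[Theorem 4.2]{GKP}. Maximal destabilizing subsheaves are unique, hence defined over $k$. The slope of a subsheaf is at most that of the subspace it spans, with equality for subbundles. Now take the supremum over all models.
\end{proof}

Let $\Omega=\Omega_{K/k}$ be the space of K\"ahler differentials. It carries a contraction $\iota$ and a Lie derivative $\partial$, given by
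$$\iota(a\,db)=ab',\qquad\partial(a\,db)=a'\,db+a\,d(b').$$
We have $\iota\partial\theta=(\iota\theta)'$ and $\partial\theta=\iota\,d\theta+d\,\iota\theta$.

For a finite set $\Phi\subset K^*$, let $S_\Phi$ be the span of the forms $d\log\phi$, $\phi\in\Phi$. Let $|\cdot|_\Phi$ be the quotient norm for the map $K^\Phi\to S_\Phi$. We make $S_\Phi$ a bundle with the norms
$$\|\theta\|_\Phi=\max\{|\theta|_\Phi,|\iota\theta|\}.$$
They decrease as $\Phi$ grows. By (\ref{der}), if $a\in\Phi$, then $\|da\|_\Phi\lesssim1$ wherever $|a|\lesssim1$.

Let $\Delta$ be a simple normal crossings divisor on a model $Z$. The bundle $\Omega_Z(\log\Delta)$ has local bases made of forms $d\log\phi$. So there is a finite set $\Phi\subset k(Z)^*$ with
\begin{equation}\label{log}
|\cdot|_\Phi\lesssim\|\cdot\|_{\Omega_Z(\log\Delta)}.
\end{equation}

\begin{lemma}\label{sub}
Let $F\subset K$ be a finitely generated extension of $k$ with $K\,dF\subset S_\Phi$. There is a finite set $\Psi\subset F^*$ such that $S_\Psi=K\,dF$ and $\|\cdot\|_\Psi\lesssim\|\cdot\|_\Phi$ on this space.
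\end{lemma}

\begin{proof}[{\bf Proof of Lemma \ref{sub}}]
By weak toroidalization \cite[Theorem 1.1]{ADK}, the inclusion $F\subset F(\Phi)$ comes from a morphism $(Z,\Delta)\to(Y,\Delta')$ of smooth projective simple normal crossings pairs which is monomial in formal local coordinates. We may require that $\Delta$ contain the divisors of all $\phi\in\Phi$. The pullback of $\Omega_Y(\log\Delta')$ is then a subbundle of $\Omega_Z(\log\Delta)$, and each $d\log\phi$ is a global section of the latter. Hence $\|\cdot\|_{\Omega_Y(\log\Delta')}\lesssim|\cdot|_\Phi$. Apply (\ref{log}) to $(Y,\Delta')$.
\end{proof}

\begin{lemma}\label{lie}
Given $\Phi$ and $\eps>0$, there are a finite set $\Xi\subset k(\Phi,\partial\Phi)^*$ and a function $\kappa\ge1$ with $\int\log\kappa\le\eps$ which have the following property. Let $\theta\in S_\Phi$. On any set of places where $\|\theta\|_\Phi\lesssim1$, we can write, at each place $w$,
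$$\partial\theta=\sum_{\phi\in\Phi}b_\phi\,d\log\phi+\sum_{\xi\in\Xi,\ |\xi|_w\le1}c_\xi\,d\xi,\qquad|b_\phi|_w,\ |c_\xi|_w\lesssim\kappa_w.$$
In particular $\|\partial\theta\|_{\Phi\cup\Xi}\lesssim\kappa$ there.
\end{lemma}

\begin{proof}[{\bf Proof of Lemma \ref{lie}}]
Using local splittings of $K^\Phi\to S_\Phi$, write $\theta=\sum a_\phi\,d\log\phi$, where the $a_\phi$ come from a finite list and $|a_\phi|_w\lesssim1$. With $\lambda_\phi=\phi'/\phi$, we get
$$\partial\theta=\sum a_\phi'\,d\log\phi+\sum a_\phi\,d\lambda_\phi.$$
The first sum has the required form by (\ref{der}).

Put the nonzero $\lambda_\phi$ and their inverses in $\Xi$, and note that $d\lambda=-\lambda^2d(1/\lambda)$. This settles the boundary places with $\kappa=1$, and likewise the interior places where all $\phi$ are units. It settles any other interior place with $\kappa=e^2$. We accept this value where some $|\ord_w\phi|$ exceeds a large constant $m_0$. Then $\int\log\kappa=O(1/m_0)\le\eps$.

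At a remaining place, put $m_\phi=\ord_w\phi$ and choose $\psi\in\Phi$ with $m=m_\psi\ne0$. The functions $\xi_\phi=\lambda_\phi-(m_\phi/m)\lambda_\psi$ are holomorphic at $w$, and $\xi_0=\psi\lambda_\psi^m$ is a unit at $w$. Only finitely many such functions occur, and we add the nonzero ones to $\Xi$. Let $b=\sum a_\phi m_\phi/m$. Since $\iota\theta=\sum a_\phi\xi_\phi+b\lambda_\psi$, we have $|b\lambda_\psi|_w\le1$. Thus
$$\sum a_\phi\,d\lambda_\phi=\sum a_\phi\,d\xi_\phi+\frac{b\lambda_\psi}m\Big(\frac{d\xi_0}{\xi_0}-d\log\psi\Big)$$
has the required form with $\kappa=1$.

The last assertion follows from $d\xi=\xi\,d\log\xi$ and $\iota\partial\theta=(\iota\theta)'$.
\end{proof}

\section{Construction of the foliation}

The spaces $S_\Phi^{>t}$ increase with $\Phi$. Denote their union by $\Omega^{>t}$. A subspace $\cM\subset\Omega$ is \textbf{integrable} if $d\cM\subset\cM\wedge\Omega$. This section is devoted to the following statement.

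\begin{prop}\label{fol}
The space $\Omega^{>0}$ is finite dimensional, integrable, and annihilated by $\iota$.
\end{prop}

\begin{lemma}\label{siegel}
Let $F^-\subset F\subset K$ be finitely generated extensions of $k$ with $\partial F^-\subset F$. Let $x=(x_1,\dots,x_e)$, $e\ge1$, be a transcendence basis of $F/F^-$ whose derivatives of positive order are algebraically independent over $F$. For each place $w$, let $y(w)$ be a transcendence basis of $F/F^-$ with $|y(w)|_w\le1$, chosen measurably from a fixed finite list. Then
$$\int\log\Big|\det\frac{\partial x}{\partial y(w)}\Big|_w\ge0.$$
\end{lemma}

\begin{proof}[{\bf Proof of Lemma \ref{siegel}}]
Give derivatives of order $i\ge1$ the weight $2i-1$. Fix $y$ in the list and put $M=\partial x/\partial y$. Let $\partial_1,\dots,\partial_e$ be the partial derivatives with respect to $y$ over $F^-$. Let $\partial_0$ be the derivation of $F$ which equals $\partial$ on $F^-$ and kills $y$. Then $c'=\partial_0c+\sum_a(\partial_ac)y_a'$ for $c\in F$. So $x^{(i)}$ is a sum of terms
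$$(\partial_{b_1}\cdots\partial_{b_t}x)\,y_{a_1}^{(i_1)}\cdots y_{a_s}^{(i_s)},\qquad s\le t,\quad i_1+\dots+i_s=i-t+s.$$
Such a term has weight $2i-1-\delta$, where $\delta=2t-s-1$. The terms with $\delta=0$ add up to $My^{(i)}$. All the others have $t\le2\delta$.

Gaussian elimination with all possible choices of pivots gives finitely many factorizations $M=G_1LG_2$ over $F$, with $L$ diagonal and $\det G_i=\pm1$. At each place one of them has $G_1,G_2$ bounded: always choose the largest pivot.

Choose a finitely generated $k$-algebra $A\subset F$ which, for all $y$ in the list, is stable under $\partial_0,\dots,\partial_e$ and contains $x$ and the entries of all these matrices and their inverses. Let $A_s$ be the span of the products of at most $s$ generators. Then $\dim_kA_s\asymp s^b$ for some $b$. Let $H_w$ be the maximum of $1$ and the absolute values of the generators. We have shown that
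\begin{equation}\label{exp}
\tilde y^{(i)}:=M^{-1}x^{(i)}=y^{(i)}+\sum_{\delta\ge1}\big(\text{terms of weight }2i-1-\delta\text{ with coefficients in }A_{C\delta}\big).
\end{equation}
Here and below, $C$ is independent of $i$ and of the parameters $\eps,J,N$ which we now introduce.

Fix $0<\eps<1$. Consider the monomials $I$ of weight at most $N$ in the derivatives of orders $1,\dots,J$. Let $N-\delta(I)$ be the weight of $I$, let $h_a(I)$ be its degree in the derivatives of the $a$-th variable, and let $|I|=\sum_ah_a(I)$. Put
$$\sigma=\sum_{i=1}^J\frac1{2i-1},\qquad h=\frac{N\sigma}{eJ+1}.$$
Call $I$ \emph{typical} if $\delta(I)\le\eps h$ and $|h_a(I)-h|\le\eps h$ for all $a$. We claim that
\begin{equation}\label{lln}
\lim_{J\to\infty}\limsup_{N\to\infty}\frac1{\#\{I\}}\sum_{I\text{ not typical}}\Big(1+\frac{|I|+\delta(I)}h\Big)^b=0.
\end{equation}
As $N\to\infty$, the rescaled exponents become uniformly distributed on a simplex. The joint limit law of $h_a/h$ and $\delta/h$ is therefore that of
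$$\frac{eJ+1}{\Sigma}\cdot\frac1\sigma\sum_i\frac{E_{a,i}}{2i-1}\qquad\text{and}\qquad\frac{eJ+1}{\Sigma}\cdot\frac{E_0}\sigma.$$
Here $E_0$ and the $E_{a,i}$ are independent exponential variables of mean one, with sum $\Sigma$. Since $\sigma\to\infty$ and $\sum(2i-1)^{-2}<\infty$, these quantities tend in probability to $1$ and $0$. They stay bounded in $L^{2b+2}$. This proves (\ref{lln}).

We look for a nonzero polynomial $Q$ of weight at most $N$ in $x',\dots,x^{(J)}$, with coefficients in $A_{\eps h}$. We require that only typical monomials occur when $Q$ is rewritten in any of the finitely many systems of variables $(G_1^{-1}x^{(i)})_i$ and $(y^{(i)})_i$. By (\ref{exp}), the coefficient of $I$ in any of these systems lies in $A_{\eps h+C(|I|+\delta(I))}$. By (\ref{lln}), there are fewer $k$-linear conditions than unknowns when $J$, and then $N$, are large. So $Q$ exists. By hypothesis it is a nonzero element of $K$.

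Fix a place $w$, take $y=y(w)$, and take a factorization with $G_1,G_2$ bounded. In the variables $G_1^{-1}x^{(i)}$, the coefficients of $Q$ are $\lesssim H^{\eps h}$. Substitute $G_1^{-1}x^{(i)}=LG_2\tilde y^{(i)}$. Since the monomials are typical, the new coefficients are $\lesssim|\det M|^hH^{C\eps h}$. Next substitute (\ref{exp}). Only monomials with $\delta(I)\le\eps h$ survive, so the same bound holds with a larger $C$.

By (\ref{der}), all $|y^{(i)}|_w\lesssim1$. Hence $|Q|_w\lesssim|\det M|_w^hH_w^{C\eps h}$. Use $\int\log|Q|=0$, divide by $h$, and let $\eps\to0$.
\end{proof}

\begin{lemma}\label{slopes}
(i) If $V\subset S_\Phi$ has $\mu_{\min}>t$, then so does $V+\partial V\subset S_{\Phi'}$ for all large $\Phi'$. In particular $\Omega^{>t}$ is stable under $\partial$.

(ii) If $t\le0$, then $\Omega^{>t}$ is integrable.

(iii) If $t<0$, then $\Omega^{>t}=K\,dL$ for a subfield $L\subset K$.
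\end{lemma}

\begin{proof}[{\bf Proof of Lemma \ref{slopes}}]
(i) The map $V\to(V+\partial V)/V$ induced by $\partial$ is $K$-linear and surjective. By Lemma \ref{lie}, applied to the frames of $V$, its norm is $\lesssim\kappa$. Use (\ref{slope}) with $\eps$ small.

(ii) Let $V=S_\Phi^{>t}$, and write $Q_{\Phi'}=S_{\Phi'}/S_{\Phi'}^{>t}$. Let $\theta=\sum a_\phi\,d\log\phi$ belong to a frame of $V$, with $|a_\phi|\lesssim1$ as before. For large $\Phi'$, the form $d\theta=\sum da_\phi\wedge d\log\phi$ satisfies $|d\theta|_{\Phi'}\lesssim1$. By Lemma \ref{lie}, $\iota\,d\theta=\partial\theta-d\,\iota\theta$ satisfies $|\iota\,d\theta|_{\Phi'}\lesssim\kappa$. The norm of $d\theta$ in $\bigwedge^2S_{\Phi'}$ is comparable to the larger of these two numbers.

So $d$ induces a $K$-linear map $V\to\bigwedge^2Q_{\Phi'}$ of norm $\lesssim\kappa$. By Lemma \ref{HN}, the target has $\mu_{\max}\le2t\le t$. For small $\eps$ the map is zero by (\ref{slope}).

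(iii) Put $\cM=\Omega^{>t}$ and $L=\{a\in K:da\in\cM\}$. Let $du_1,\dots,du_q$ be independent modulo $\cM$, and let
$$K'=\Big\{a\in K:da\in\cM+\sum K\,du_i\Big\}.$$
It suffices to prove that $K'$ is algebraic over $L(u_1,\dots,u_q)$. Indeed, any $\theta\in\cM$ lies in $K\,dK'$ for a suitable choice of the $u_i$. It then lies in $K\,dL+\sum K\,du_i$, and hence in $K\,dL$.

For $a\in K'$ write $da\equiv\sum\xi_i(a)\,du_i$ modulo $\cM$. By (ii), $\sum d\xi_i(a)\wedge du_i=0$ in $\bigwedge^2(\Omega/\cM)$. So the $\xi_i$ are commuting derivations of $K'$, with field of constants $L$.

Suppose that $u_0\in K'$ is transcendental over $L(u_1,\dots,u_q)$. Let $\mathbf v\in K^h$ be the vector of monomials of degree at most $N$ in $u_0,\dots,u_q$, so that $h\asymp N^{q+1}$. Let $O_s$ be the span of the $\xi^I\mathbf v$ with $|I|\le s$, and put $G_s=O_s/O_{s-1}$. The monomials are linearly independent over $L$. By the Wronskian criterion, $O_s=K^h$ for large $s$. Also $\deg G_0\ge-CN$.

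For large $\Phi$, differentiation of the entries defines a $K$-linear map
$$O_s\longrightarrow(K^h/O_s)\otimes Q_\Phi.$$
Its norm is $\lesssim1$ once $\Phi$ contains the nonzero entries of the frames of $O_s$. Let $U\subset Q_\Phi$ be the span of the $du_i$. For large $\Phi$, the map sends $\xi^I\mathbf v$ to $\sum_i\xi_i\xi^I\mathbf v\otimes du_i$. It therefore induces a surjection $G_s\otimes U^*\to G_{s+1}$ of norm $\lesssim1$.

We have $\mu_{\min}(U^*)\ge|t|$. By Lemma \ref{HN} and induction, $\mu_{\min}(G_s)\ge s|t|-CN$. Since $\sum_s\deg G_s=0$, at least half of the total dimension comes from $s\le2CN/|t|$. But $\dim O_s\le(s+1)^q$. Hence $h=O(N^q)$, a contradiction.
\end{proof}

\begin{proof}[{\bf Proof of Proposition \ref{fol}}]
Integrability has been proved. The map $\iota:S_\Phi\to K$ has norm at most one, so it kills $\Omega^{>0}$ by (\ref{slope}).

Suppose that $\Omega^{>0}$ has infinite dimension. For a subspace $V$ write $V_i=V+\partial V+\dots+\partial^iV$. The module $\Omega$ has $n$ generators over the left Noetherian ring $K[\partial]$. So its submodule $\Omega^{>0}$ is generated by some $P\subset S_\Phi$ with $\mu_{\min}(P)>c>0$, and $\dim P_i\ge i$. Put $\gamma=c/(2n)$. In the same way, $\cM=\Omega^{>-\gamma}$ is generated by some $V\supset P$ with $\mu_{\min}(V)>-\gamma$.

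By Lemma \ref{slopes}(iii), there is a finitely generated extension $F_0$ of $k$ with $V\subset K\,dF_0\subset\cM$. Let $F_j$ be generated by $F_0$ and its derivatives of order at most $j$, and let $W_j=K\,dF_j$. The linear maps
$$\partial:W_j/W_{j-1}\to W_{j+1}/W_j$$
are surjective. After replacing $F_0$ by some $F_j$, they are bijective for all $j\ge1$. The common dimension $e$ of these quotients satisfies $1\le e\le n$.

We claim that $\deg(W_j/W_{j-1})\le0$ for $j\ge1$, with the norms from any $S_\Phi\supset W_j$. By Lemma \ref{sub}, we may assume that $\Phi\subset F_j^*$ and $S_\Phi=W_j$. Let $\Xi\subset F_{j+1}$ and $\kappa$ be given by Lemma \ref{lie}. Let $x$ be a transcendence basis of $F_{j+1}/F_j$. Let $\sigma\in\det(W_j/W_{j-1})$ be the element which $\partial$ maps to $dx_1\wedge\dots\wedge dx_e$.

At a place $w$, lift a frame of $W_j/W_{j-1}$ to forms $\theta_1,\dots,\theta_e$ of norm $\lesssim1$. Modulo $W_j$, the product $\partial\theta_1\wedge\dots\wedge\partial\theta_e$ is a combination of forms $dy_1\wedge\dots\wedge dy_e$ with $y\in\Xi^e$ and $|y|_w\le1$. The coefficients are $\lesssim\kappa^e$. Let $y(w)$ give the largest term. Then
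$$|\det(\partial x/\partial y(w))|_w\lesssim\kappa_w^e\|\sigma\|_w.$$
Lemma \ref{siegel} applies to $F_j\subset F_{j+1}$, because $dx^{(i)}$ is a basis of $W_{j+i+1}/W_{j+i}$. It gives $\deg(W_j/W_{j-1})\le e\eps$, and the claim follows.

Choose $s$ with $W_0\subset V_s$. Then $W_{i-s}\subset V_i\subset W_i$ for $i\ge s$. Fix $i$ and take $\Phi$ large. By Lemma \ref{slopes}(i),
$$\mu_{\min}(P_i)>c,\qquad\mu_{\min}(V_i)>-\gamma,\qquad\mu_{\min}(W_i)>-C,$$
with $C>0$ independent of $i$. The successive quotients of the chain
$$W_0\subset W_0+P_i\subset W_0+V_i\subset W_i$$
are images of $P_i$, $V_i$ and $W_i$. Together with the claim, this yields
$$0\ge\deg(W_i/W_0)\ge c(i-\dim W_0)-\gamma ei-Ces.$$
Since $\gamma e\le c/2$, this is impossible for large $i$.
\end{proof}

\section{Discs in the leaves of an algebraic foliation}

Let $\pi:Z\to X$ be a surjective morphism of smooth projective $k$-varieties. Let $\cN$ be a nonzero proper integrable subspace of $\Omega_{k(Z)/k}$. It is the conormal space of a foliation on $Z$. Fix a Hermitian metric on $\Omega_X(\log D)$.

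\begin{prop}\label{disc}
There is a set $\E(Z,\cN)\subset X$ of Hausdorff dimension at most $2n-2$ with the following property. Let $g:\C\to Z$ be $k$-dense and tangent to the foliation. Put $f=\pi\circ g$, and assume that $f(z_0)\notin\E(Z,\cN)$. Then there is a constant $C$ such that the following holds whenever
$$B\ge C,\qquad|z_0|+2\le r\le B,\qquad T_g(r+1/B)\le B.$$
Let $\omega$ be a section of $f^*\Omega_X^\rho(\log D)$, $\rho\ge1$, continuous on $|z|\le r$ and holomorphic inside, whose pullback to $Z$ takes values in $\bigwedge^\rho\cN$. If $\|\omega\|\le1$ on $|z|=r$ and $\|\omega\|\le e^B$ on $|z|\le r$, then $\|\omega(z_0)\|\le B^C$.
\end{prop}

The exceptional set comes from the next lemma. Here $\mathbb D$ is the unit disc.

\begin{lemma}\label{motion}
Let $\mathcal Q\subset\C[\mathsf u_1,\dots,\mathsf u_n,v_1,\dots,v_l]$ be a finite set of polynomials whose degrees add up to at most $\beta\ge2$. There is a nonzero $R\in\C[\mathsf u]$ of degree at most $\beta^{C(l)}$ with the following property. Given a holomorphic map $\mathsf u:\mathbb D\to\{R\ne0\}$, one can attach to every $v\in\C^l$ a holomorphic map $v(\cdot):\mathbb D\to\C^l$ with $v(0)=v$, so that:

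(i) the function $v_i(\cdot)$ depends only on $v_1,\dots,v_i$;

(ii) for $Q\in\mathcal Q$, the function $Q(\mathsf u(s),v(s))$ vanishes identically or nowhere;

(iii) the derivatives at $s=0$ satisfy $|\dot v_i|\le2|v_i|\,(|\log|v_i||+5)$.
\end{lemma}

\begin{proof}[{\bf Proof of Lemma \ref{motion}}]
We prove (i) and (ii) by induction on $l$. For $l=0$, let $R$ be the product of the nonzero members of $\mathcal Q$.

For $l>0$ we use Collins' projection \cite{Co}. View the members of $\mathcal Q$ as polynomials in $v_l$, and form all their truncations by dropping leading terms. Let $\mathcal Q'$ consist of their coefficients, together with the principal subresultant coefficients of each pair of truncations and of each truncation with its derivative. The degrees in $\mathcal Q'$ add up to $\beta^{O(1)}$. Apply the induction hypothesis to $\mathcal Q'$.

Along any of the resulting discs, each $Q$ is either zero as a polynomial in $v_l$, or has constant degree and a constant number of distinct roots. The greatest common divisor of two nonzero ones also has constant degree. Hence the roots are holomorphic functions on $\mathbb D$, and any two of them agree everywhere or nowhere. They form a holomorphic motion of a finite set. By S{\l}odkowski's theorem \cite{Sl}, every holomorphic motion over $\mathbb D$ extends to a holomorphic motion of $\C$. Let $v_l(s)$ be the orbit of $v_l$.

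To obtain (iii), first add all $v_i$ and $v_i-1$ to $\mathcal Q$. Then $v_i(s)$ is constant or omits $0$ and $1$, and (iii) is Landau's inequality in the form of \cite{He}.
\end{proof}

We also use a standard consequence of the inequalities of Lelong and Crofton. In a ball of radius $\varrho$, the $\delta$-neighbourhood of a complex hypersurface of degree $d$ has
\begin{equation}\label{tube}
\text{relative volume }O(d\,\delta^2/\varrho^2).
\end{equation}

\begin{proof}[{\bf Proof of Proposition \ref{disc}}]
\emph{Step 1: approximate equations for the leaves.}
Let $\Phi\subset k(X)^*$ be a finite set such that the forms $d\log\phi$ include a local basis of $\Omega_X(\log D)$ near every point. Let $X^\circ\subset X\setminus D$ be a dense Zariski open set on which all $\phi\in\Phi$ are units, and which has \'etale coordinates $u=(u_1,\dots,u_n)$.

Choose a dense affine open set $U\subset\pi^{-1}(X^\circ)$ with \'etale coordinates $x_1,\dots,x_\ell$, $y_1,\dots,y_M$, such that $\cN$ has a basis
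$$\theta_a=dy_a-\sum_i\Theta_{ai}\,dx_i,\qquad\Theta_{ai}\in k[U].$$
The vector fields $\nabla_i=\partial/\partial x_i+\sum_a\Theta_{ai}\,\partial/\partial y_a$ commute. Embed $U$ as a closed subvariety of an affine space, so that the coordinates include all $x_i$, $y_a$, $u_b$ and $\phi^{\pm1}$.

For a large integer $N$ put $j=\lfloor c_0N^{1+1/\ell}\rfloor$, with $c_0>0$ small. For each $a$, we seek a nonzero polynomial $P_a(p;\sX,\sY)$ of degree at most $N$ in $(\sX,\sY)\in\C^\ell\times\C$, with coefficients regular in $p\in U$. We require that $P_a(p;x,y_a)$ vanish at $p$ to order $j$ along the leaf through $p$. This gives at most $j^\ell$ linear equations over $k[U]$, one for each $\nabla^I$ with $|I|<j$. There are $\binom{N+\ell+1}{\ell+1}>j^\ell$ unknowns. Cramer's rule provides a solution of degree $N^{O(1)}$ in $p$. We multiply it by $\sY(\sY-1)$ and keep the name $P_a$.

\emph{Step 2: the exceptional set.}
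Apply Lemma \ref{motion} to the blocks of variables $\mathsf u,p,q,c,e,e',t$, in this order. The set $\mathcal Q$ consists of the equations of $U$ in $p$ and in $q$, and of the polynomials
\begin{equation}\label{list}
\begin{gathered}
P_a(p;x(q)+c,\,y_a(q)+e_a),\qquad P_a(p;x(q)+c,\,y_a(q)+e_a+e_a'),\\
u_b(q)-\mathsf u_b-t_b.
\end{gathered}
\end{equation}
The number of variables does not depend on $N$. So we get a polynomial $R_N$ of degree $N^{O(1)}$.

Let $\E_0$ be the set of $\mathsf u\in\C^n$ such that, for every $\lambda$, we have $\operatorname{dist}(\mathsf u,\{R_N=0\})\le N^{-\lambda}$ for infinitely many $N$. By (\ref{tube}), a bounded part of such a neighbourhood is covered by $N^{O(1)+\lambda(2n-2)}$ balls of radius $N^{-\lambda}$. As $\lambda$ is arbitrary, $\E_0$ has Hausdorff dimension at most $2n-2$. Put
$$\E(Z,\cN)=(X\setminus X^\circ)\cup u^{-1}(\E_0).$$

Now let $g$ and $z_0$ be as in the statement, and put $u^0=u(f(z_0))$. There is $\lambda$ such that, for large $N$, the distance from $u^0$ to $\{R_N=0\}$ exceeds $\delta=N^{-\lambda}$. So Lemma \ref{motion} applies to the $n$ discs $u^0+\delta s\,\mathbf e_b$, where $(\mathbf e_b)$ is the standard basis of $\C^n$.

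Fix $z_1$ with $|z_1|<1$ such that $g(z_1)$ lies in no proper closed $k$-subvariety of $Z$. From now on $p=g(z_1)$. By Lemma \ref{motion}(i), the velocity $\dot p^{\,b}\in T_pU$ given by the $b$-th disc does not depend on the later variables.

\emph{Step 3: the equations remain accurate along the whole disc.}
From now on, constants may depend on $g$ and $z_0$, and $B$ is large. On $|z|<r+1/B$, write the affine coordinates of $g$ as $g_i/g_0$. Normalize the holomorphic vector $(g_i)$ to have norm one on the boundary circle. Then $|g_i|\le1$, and $|g_0(z_1)|\ge e^{-CB}$ by the bound on $T_g$.

By the Poisson--Jensen formula, $g_0$ has at most $B^C$ zeros in $|z|\le r+1/(2B)$. Call $z$ \emph{regular} if $|z|\le r+1/(4B)$ and its distance from these zeros is at least $e^{-7B}$. The same formula gives $\log|g_0|\ge-B^C$ at regular points. Write $\omega=\sum_A\omega_A\theta_A$ in the basis of $\bigwedge^\rho\cN$ given by the $\theta_a$. There is $C_1\geq1$ such that, at regular points, $1/g_0$, the coordinates of $g$, their first derivatives, and (for $|z|\le r$) the $\omega_A$ are bounded by
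$$\Lambda=\exp(B^{C_1}).$$
Put
$$\varrho=\Lambda^{-B},\qquad\tau=\varrho^3,\qquad N=\lceil B^{\ell(2C_1+7)}\rceil,\qquad j_1=\lfloor j/B^{C_1+3}\rfloor.$$
Then $j_1/N\ge B^{C_1+3}$, which is much larger than $\log(1/\tau)$.

Scale $P_a(p;\cdot)$ so that its largest coefficient has modulus one, and put $F=P_a(p;x,y_a)$. Let $|I|\le j_1$. The function $\nabla^IF$ is a polynomial of degree $O(j_1)$ in the coordinates of $U$, with coefficients at most $\Lambda^{Cj_1}$. Its composition with $g$ vanishes at $z_1$ to order at least $j-j_1$. Clear the denominator, which is a power of $g_0$, and apply the Schwarz lemma. At regular points with $|z|\le r$ we obtain
$$|\nabla^IF(g(z))|\le e^{-(j-j_1)/(CB^2)}\Lambda^{Cj_1}\le e^{-j_1}.$$
Near $g(z)$, the leaf is a graph $y=\hat y(\sX)$ over a ball of radius $\Lambda^{-C}$, on which all coordinates are at most $2\Lambda$. Taylor's formula on this graph gives
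\begin{equation}\label{small}
|P_a(p;\sX,\hat y_a(\sX))|\le e^{-j_1/2}\qquad\text{for }|\sX-x(g(z))|\le2\varrho.
\end{equation}

\emph{Step 4: good cells.}
Let $\Delta_a(\sX)$ be the product of the leading coefficient of $P_a(p;\cdot)$ in $\sY$ and the discriminant of its square-free part. It is a nonzero polynomial of degree $O(N^2)$. Since $p$ is generic over $k$, the distinct roots of $P_a$ are holomorphic functions near $(p,\sX)$ whenever $\Delta_a(\sX)\ne0$.

Cut the region $\{|z|\le r,\ |z-z_0|\ge e^{-5B}\}$ into cells by a square grid of mesh $\tau$. Pick a point $z_S$ in each cell $S$. For $c\in\C^\ell$ with $|c|\le\varrho$, let $\mathbb B_S$ be the ball with centre $x(g(z_S))+c$ and radius $16\Lambda\tau$. Call $S$ \emph{good} if its square consists of regular points and no $\Delta_a$ vanishes on $\mathbb B_S$.

Average (\ref{tube}) over $c$. This shows that we can fix $c$ so that at most $CB^2N^2\Lambda^2\varrho^{-2}$ cells satisfy the first condition but not the second. The cells failing the first condition lie close to at most $B^C$ discs of radius $e^{-7B}$. Hence the edges between good and bad cells have total length at most $B^Ce^{-7B}$. The same bound holds for the part of the inner circle lying in bad cells.

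Let $S$ be good, and let $\hat y$ describe the leaf through $g(z_S)$. We claim that there is a holomorphic root $w_a$ of $P_a(p;\sX,\cdot)$ on $\mathbb B_S$ with
\begin{equation}\label{root}
|w_a-\hat y_a|\le\tau^8\quad\text{on }\tfrac14\mathbb B_S.
\end{equation}
Consider the product of $\min\{1,|w-\hat y_a|\}$ over all roots $w$, with multiplicity. It equals the left side of (\ref{small}) divided by the Mahler measure of $P_a(p;\sX,\hat y_a+\sY)$ as a polynomial in $\sY$. This measure is at least $\Lambda^{-CN}|G(\sX)|$, where $G$ is the coefficient of any power of $\sY$ in $P_a(p;\cdot)$. Take a $G$ having a coefficient of modulus one. After rescaling to the unit ball, we see that the mean of $\log|G|$ over $\frac14\mathbb B_S$ is at least $-CN\log(1/\tau)$.

So for some root $w_a$, the mean of $\log\min\{1,|w_a-\hat y_a|\}$ over $\frac14\mathbb B_S$ is at most $-j_1/(3N)$. Distinct roots do not meet on $\mathbb B_S$, and $0,1$ are roots. Thus $w_a$ is constant or omits $0$ and $1$. By Schottky's theorem, $|w_a|\le\Lambda^C$ on $\frac34\mathbb B_S$. The submean inequality now gives
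$$\log|w_a-\hat y_a|\le C\log\Lambda-j_1/(CN)\quad\text{on }\tfrac14\mathbb B_S.$$
This proves (\ref{root}).

\emph{Step 5: the velocities of the roots.}
Let $\eta_a^b(\sX)$ be the derivative of $w_a$ with respect to $p$ in the direction $\dot p^{\,b}$. Fix a set $\mathcal B\subset\{1,\dots,n\}$ of $\rho$ indices. On a good cell $S$, define
$$h_S(z)=\sum_A\omega_A(z)\det\big(\eta_a^b(x(g(z))+c)\big)_{a\in A,\,b\in\mathcal B}.$$
This function is continuous on $S$ and holomorphic inside.

For $z\in S$, put $\sX=x(g(z))+c$. Use Lemma \ref{motion} with the initial values
$$q=g(z),\qquad e_a=w_a(\sX)-y_a(q),\qquad e'_a=0,\qquad t=u(q)-u^0.$$
All members of $\mathcal Q$ vanish at $s=0$, hence for all $s$. Let $\xi^b\in T_qU$ be the velocity of $q$ for the $b$-th disc. Lemma \ref{motion}(iii) gives $|\xi^b|\le\Lambda^2$. It also gives $|d\log\phi(\xi^b)|\le C\log\Lambda$ for $\phi\in\Phi$. So $d\pi(\xi^b)$ has norm at most $B^C$ in $T_X(-\log D)$.

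Differentiating the first relation in (\ref{list}) gives
$$\eta_a^b+\partial_\sX w_a\cdot(dx(\xi^b)+\dot c)=dy_a(\xi^b)+\dot e_a.$$
By (\ref{root}) and Cauchy's estimate, $|e_a|$ and $|\partial_\sX w_a-\Theta_a(q)|$ are at most $\Lambda^C\varrho$. By Lemma \ref{motion}(iii), $|\dot c|$ and $|\dot e_a|$ are at most $\Lambda^C\varrho^{1/2}$. Hence $|\eta_a^b-\theta_a(\xi^b)|\le\Lambda^C\varrho^{1/2}$, and so
\begin{equation}\label{bound}
\big|h_S(z)-\omega(z)\big((\xi^b)_{b\in\mathcal B}\big)\big|\le1,\qquad|h_S(z)|\le B^C\|\omega(z)\|+1.
\end{equation}

On the inner circle we have $|t|\le Ce^{-5B}$. The last relation in (\ref{list}) then gives $du(\xi^b)=\delta\mathbf e_b+O(e^{-2B})$. In the coordinates $u$, Cauchy's estimate gives $\omega(z)=\omega(z_0)+O(e^{-4B})$ there. Therefore
\begin{equation}\label{centre}
h_S(z)=\delta^\rho\,\omega(z_0)\big((\partial/\partial u_b)_{b\in\mathcal B}\big)+O(1)\qquad\text{for }|z-z_0|=e^{-5B}.
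\end{equation}

Finally, let $z$ lie in two good cells $S$ and $\tilde S$, with roots $w_a$ and $\tilde w_a$. Both roots approximate the leaf through $g(z)$. So at $\sX$ we have $|\tilde w_a-w_a|\le2\tau^8$ and $|\partial_\sX(\tilde w_a-w_a)|\le\tau^7$. This time take $e'_a=\tilde w_a(\sX)-w_a(\sX)$. The first two relations in (\ref{list}) give
$$\tilde\eta_a^b-\eta_a^b=\dot e_a'-\partial_\sX(\tilde w_a-w_a)\cdot(dx(\xi^b)+\dot c).$$
Since $|\dot e'_a|\le C\tau^4$, it follows that
\begin{equation}\label{jump}
|h_S(z)-h_{\tilde S}(z)|\le\tau^3.
\end{equation}

\emph{Step 6: Cauchy's theorem.}
Add up the identities $\int_{\partial S}h_S(z)\,dz/(z-z_0)=0$ over all good cells. The kernel is at most $e^{5B}$.

By (\ref{jump}), the edges between two good cells contribute $O(B^2\tau^2e^{5B})$. By (\ref{bound}), the edges between good and bad cells contribute at most $B^Ce^Be^{5B}e^{-7B}$. Both quantities tend to zero. By (\ref{bound}) again, the outer circle contributes at most $B^C$.

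At least half of the inner circle lies in good cells. So (\ref{centre}) gives
$$\delta^\rho\,\big|\omega(z_0)\big((\partial/\partial u_b)_{b\in\mathcal B}\big)\big|\le B^C.$$
Since $1/\delta=N^\lambda\le B^C$ and $\mathcal B$ is arbitrary, the proposition is proved.
\end{proof}

\section{Proof of the Main Theorem}

Let $\E$ be the union of all proper closed $k$-subvarieties of $X$ and of all the sets $\E(Z,\cN)$. This is a countable union, so its Hausdorff dimension is at most $2n-2$. Let $f(z_0)\notin\E$. Then $f$ is $k$-dense. We first assume that $f$ is transcendental, and suppose that (i) or (ii) fails for some $\eps>0$.

We begin by choosing the radii. Let $\phi_1,\dots,\phi_s\in k(X)$ be the reciprocals of local equations for $D$ on a finite open cover. List the poles $a_1,a_2,\dots$ of the functions $\phi_i\circ f$ by increasing modulus. Discard the radii within $l^{-2}$ of some $|a_l|$; they have finite measure. Among the remaining radii allowed in Section 2, choose $r=r_\nu\to\infty$ at which the inequality fails. In case (ii) we choose $r_\nu$ so that it fails with $C=\nu$. Since $T_{f,K_X+D}=O(T)$, we then have
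\begin{equation}\label{M}
\log^+\log^+M_f(r)=o(T(r))\qquad\text{in case (ii)}.
\end{equation}

Put norms on $W=K\,dk(X)$ as follows. At boundary places use the norm $\|\cdot\|_{\log}$ of $\Omega_X(\log D)$. At interior places use the norm of $\Omega_X$ in case (i), and the norm $\max\{\|\theta\|_{\log},|\iota\theta|\}$ in case (ii). Define degrees by the same formula as before.

At a point $w\in f^{-1}(D)$, the unit ball is a sublattice of $f^*\Omega_X(\log D)$. In case (i) its colength is $\ord_wf^*D$. In case (ii) its colength is one, because $\iota$ has a simple pole. Hence
$$\deg W=\lim\frac{T_{f,K_X}(r)+m_f(r,D)}{T(r)}\quad\text{or}\quad\deg W=\lim\frac{T_{f,K_X+D}(r)-N_f^{[1]}(r,D)}{T(r)},$$
respectively. In both cases $\deg W\ge\eps$.

Let $P\subset W$ be a subspace of positive degree and of least possible dimension $\rho$. Every nonzero quotient of $P$ has degree at least $\deg P$. By (\ref{log}) and (\ref{lld}), $\|\cdot\|_\Phi\lesssim\|\cdot\|$ on $W$ for a suitable $\Phi$. So $P\subset\Omega^{>0}$.

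By Proposition \ref{fol}, $\Omega^{>0}=K\cN$ for some model $Z$ over $X$ and some integrable subspace $\cN\subset\Omega_{k(Z)/k}$. Since $\iota\cN=0$, the lift $g$ of $f$ to $Z$ is tangent to the foliation. Since $g$ is nonconstant, $\cN$ is a proper subspace.

Take $0\ne\sigma\in\det P$, and view it as a meromorphic section of $f^*\Omega_X^\rho(\log D)$. For each $r=r_\nu$, multiply $\sigma$ by a quotient of finite Blaschke products and by an outer function. We obtain a section $\omega$ whose norm is one at every place. In particular $\omega$ is holomorphic in $|z|<r$ and continuous up to the circle.

The Poisson--Jensen formula expresses $\log\|\omega(z_0)\|$, up to $O(\log r)$, as the sum defining $\deg P$, but with the Green function and harmonic measure at $z_0$ in place of those at $0$. By Harnack's inequality, the ratio of the two weights at $w$ tends to one as $|w|\to\infty$, uniformly in $r$. Since $\int\big|\log\|\sigma\|\big|<\infty$, we get
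\begin{equation}\label{large}
\lim\frac{\log\|\omega(z_0)\|}{T(r)}=\deg P>0.
\end{equation}

We next bound $\omega$ inside the disc. In case (i), $\omega$ is a holomorphic section of $f^*\Omega_X^\rho$, which is a subbundle of a trivial bundle. The maximum principle gives
$$\|\omega(z)\|_{\log}\le C\max_{|\zeta|=r}\max_i|\phi_i(f(\zeta))|\le\exp\big((rT(r))^C\big).$$
The last inequality follows from the Poisson--Jensen formula, (\ref{borel}) and the choice of radii.

In case (ii), the Laplacian of $\log\|\omega\|_{\log}$ is at least $-C\|f'\|^2$. Hence
$$\log\|\omega(z)\|_{\log}\le C\int_{|\zeta|<r}\log\frac{2r}{|\zeta-z|}\,\|f'(\zeta)\|^2\,dA(\zeta)\le(rT(r))^C\big(1+\log^+M_f(r)\big).$$
To see the last inequality, split the integral at $|\zeta-z|=1/(1+M_f(r))$, and note that $\int_{|\zeta|<r}\|f'\|^2dA=O(rT(r)^2)$ by (\ref{borel}).

By these bounds, (\ref{lld}) and (\ref{M}), Proposition \ref{disc} applies in both cases with a number $B$ such that $\log B=o(T(r))$. It gives $\log\|\omega(z_0)\|\le o(T(r))$. This contradicts (\ref{large}).

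It remains to treat a rational curve $f$. The transcendental curve $f\circ\sin$ has the same image, and $\log^+\log^+M_{f\circ\sin}(r)=O(\log r)$. Applying (ii) to it gives
$$\deg f^*(K_X+D)\le\#\{z\in\C:f(z)\in D\}.$$
Hence $T_{f,K_X+D}(r)\le N_f^{[1]}(r,D)+O(1)$, which implies both (i) and (ii). The Main Theorem is proved. \qed

\medskip
We end with the consequence for moving hypersurfaces. The hypotheses of position and nondegeneracy in Theorem \ref{B} are replaced by a condition at a single point, and the factors $1/d_j$ disappear.

\begin{theorem}\label{moving}
Fix positive integers $n,d_1,\dots,d_q$. There is a set
$$\E\subset\PP^n\times\PP^{n_{d_1}-1}\times\dots\times\PP^{n_{d_q}-1}$$
of Hausdorff codimension at least two with the following property. Let $f:\C\to\PP^n(\C)$ be nonconstant, and let $D_1,\dots,D_q$ be moving hypersurfaces of degrees $d_1,\dots,d_q$. Assume that $(f(z),D_1(z),\dots,D_q(z))\notin\E$ for at least one $z$. Then, for each $\eps>0$,
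$$\|\ \sum_jm_f(r,D_j)\le(n+1+\eps)T_f(r)+\sum_j(n_{d_j}+\eps)T_{D_j}(r).$$
In particular, (\ref{Pn}) holds if the $D_j$ are slowly moving.
\end{theorem}

\begin{proof}[{\bf Proof of Theorem \ref{moving}}]
Let $X$ be the product above. The $q$ universal hypersurfaces in $X$ are smooth and meet transversally, as one sees by differentiating their equations with respect to the coefficients. The tangent bundle of $X$ is globally generated, and $K_X=\mathcal O(-n-1,-n_{d_1},\dots,-n_{d_q})$. Apply part (i) of the Main Theorem to the curve $(f,D_1,\dots,D_q)$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{ADK} Abramovich, D.; Denef, J.; Karu, K. Weak toroidalization over non-closed fields. Manuscripta Math. 142 (2013), 257--271.
\bibitem{BM} Bogomolov, F.; McQuillan, M. Rational curves on foliated varieties. Foliation theory in algebraic geometry, Springer, 2016, 21--51.
\bibitem{Bo} Bost, J.-B. Algebraic leaves of algebraic foliations over number fields. Publ. Math. IH\'ES 93 (2001), 161--221.
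\bibitem{CP} Campana, F.; P\u aun, M. Foliations with positive slopes and birational stability of orbifold cotangent bundles. Publ. Math. IH\'ES 129 (2019), 1--49.
\bibitem{Ca} Cartan, H. Sur les z\'eros des combinaisons lin\'eaires de $p$ fonctions holomorphes donn\'ees. Mathematica (Cluj) 7 (1933).
\bibitem{Co} Collins, G. E. Quantifier elimination for real closed fields by cylindrical algebraic decomposition. Lecture Notes in Comput. Sci. 33, Springer, 1975, 134--183.
\bibitem{De} Demailly, J.-P. Holomorphic Morse inequalities and the Green--Griffiths--Lang conjecture. Pure Appl. Math. Q. 7 (2011), 1165--1207.
\bibitem{DT} Dethloff, G.; Tan, T. V. A second main theorem for moving hypersurface targets. Houston J. Math. 37 (2011), 79--111.
\bibitem{ES} Eremenko, A. E.; Sodin, M. L. Distribution of values of meromorphic functions and meromorphic curves from the standpoint of potential theory. St. Petersburg Math. J. 3 (1992), 109--136.
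\bibitem{GKP} Greb, D.; Kebekus, S.; Peternell, T. Movable curves and semistable sheaves. Int. Math. Res. Not. 2016, 536--570.
\bibitem{Gr} Griffiths, P. Holomorphic mappings: survey of some results and discussion of open problems. Bull. Amer. Math. Soc. 78 (1972), 374--382.
\bibitem{GHX1} Guo, B.; Hou, L.; Xie, S.-Y. Entire curves on surfaces of log general type. arXiv:2612.24584.
\bibitem{GHX2} Guo, B.; Hou, L.; Xie, S.-Y. A sharp second main theorem for entire curves on surfaces. arXiv:2612.40979.
\bibitem{HL} Heier, G.; Levin, A. A Schmidt--Nochka theorem for closed subschemes in subgeneral position. arXiv:2308.11460.
\bibitem{He} Hempel, J. A. The Poincar\'e metric on the twice punctured plane and the theorems of Landau and Schottky. J. London Math. Soc. (2) 20 (1979), 435--445.
\bibitem{HVX} Huynh, D. T.; Vu, D.-V.; Xie, S.-Y. Entire holomorphic curves into projective spaces intersecting a generic hypersurface of high degree. Ann. Inst. Fourier 69 (2019), 653--671.
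\bibitem{NC} The Nochka--Cartan theorem for divisors on projective varieties. Preprint, arXiv:2612.27923.
\bibitem{PP} Parusi\'nski, A.; P\u aunescu, L. Arc-wise analytic stratification, Whitney fibering conjecture and Zariski equisingularity. Adv. Math. 309 (2017), 254--305.
\bibitem{Ru} Ru, M. A defect relation for holomorphic curves intersecting hypersurfaces. Amer. J. Math. 126 (2004), 215--226.
\bibitem{Sl} S{\l}odkowski, Z. Holomorphic motions and polynomial hulls. Proc. Amer. Math. Soc. 111 (1991), 347--355.
\bibitem{Vo} Vojta, P. Diophantine approximation and Nevanlinna theory. Lecture Notes in Math. 2009, Springer, 2011, 111--224.
\bibitem{YY} Yan, Q.; Yu, G. Cartan's conjecture for moving hypersurfaces. arXiv:1706.05896.
\bibitem{Yo} Yomdin, Y. The geometry of critical and near-critical values of differentiable mappings. Math. Ann. 264 (1983), 495--515.
\end{thebibliography}
\end{document}
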